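\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\CT}{C_c^\infty}
\newcommand{\Pbf}{\mathbf{P}}
\newcommand{\abf}{\mathbf{a}}
\newcommand{\cbf}{\mathbf{c}}
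\newcommand{\Lb}{\mathsf{L}}
\newcommand{\Hb}{\mathsf{H}}
\newcommand{\Hs}{\mc{H}_{\mathrm{s}}}
\newcommand{\Hd}{\mc{H}_{\mathrm{d}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Scattering theory of complete anti-de Sitter $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quotient $M=\Gamma\backslash \AdS_3$ of anti-de Sitter space by a finitely generated discontinuous group is described by a Fuchsian representation $j$ and a second representation $\rho$, which need be neither injective nor discrete. We prove that whenever $M$ has infinite volume, the spectrum of its pseudo-Riemannian Laplacian $\Box$ in $(1/4,\infty)$ is purely absolutely continuous. We continue the Eisenstein series of $\Gamma$ up to the critical line and show that they diagonalize this part of $\Box$, with an explicit Plancherel measure. Cusps are allowed, and there is no assumption on the critical exponent. When $j$ and $\rho$ are both convex co-compact we determine the nature of the whole spectrum and continue the resolvent meromorphically to $\C$. The quotients considered here are in general non-standard, with Zariski dense holonomy.
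\end{abstract}

\maketitle

\section{Introduction}

Complete anti-de Sitter $3$-manifolds are the Lorentzian counterparts of complete hyperbolic $3$-manifolds. We take as model space $\AdS_3$ the group $G=\PSL(2,\R)$ with its Killing metric, on which $G\times G$ acts isometrically by $(g_1,g_2)\cdot g=g_1gg_2^{-1}$. If a torsion-free discrete subgroup $\Gamma\subset G\times G$ acts properly discontinuously, then $M=\Gamma\backslash\AdS_3$ is a geodesically complete Lorentzian manifold of constant negative curvature. Its pseudo-Riemannian Laplacian $\Box$ is induced by the Casimir operator. We normalize it so that on right $\mathrm{PSO}(2)$-invariant functions it is the non-negative Laplacian $\Delta$ of the hyperbolic plane $\HH$.

Let us first recall the Riemannian picture. On a geometrically finite hyperbolic surface of infinite area, the spectrum of the Laplacian in $(1/4,\infty)$ is purely absolutely continuous and is described by Eisenstein series. The bottom of the spectrum is determined by the critical exponent, and the resolvent continues meromorphically. We refer to \cite{Pat,LP,Bor} for surfaces and to \cite{Sul,MM,GZ,BO} for higher dimensions and other spaces of rank one. The Eisenstein series need not converge on the critical line. They are continued there by Fredholm theory, which relies on ellipticity and on the compactness of a core.

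For a pseudo-Riemannian locally symmetric space, the problem of constructing the spectral decomposition and describing the spectral measure goes back to Kobayashi; see \cite[Chapter 1]{KK2} and \cite[Section 1.1]{MO}. Two kinds of results are available. Kassel and Kobayashi \cite{KK1} constructed $L^2$-eigenfunctions by periodizing the discrete series. For \emph{standard} quotients, where $\Gamma$ lies in a reductive subgroup acting properly, the problem can in many cases be transferred to a Riemannian one \cite{KK2,MO}. A Zariski dense group admits no such reduction, and Mehdi and Olbrich \cite[Section 1.3]{MO} single out the continuation of Eisenstein series as the step at which the Riemannian scattering method breaks down.

In this paper we solve the scattering problem for the quotients of $\AdS_3$ of infinite volume. For $\Gamma$ finitely generated, torsion-free and non-abelian, we prove the following.

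\begin{enumerate}[leftmargin=*]
\item[(I)] The space $L^2(M)$ splits into a part coming from the discrete series and a part $\Hs$ on which $\Box\geq0$. Whether $\Box|_{\Hs}$ has spectrum below $1/4$, and where it begins, is decided by a critical exponent.
\item[(II)] If $M$ has infinite volume, then $\Box$ has neither eigenvalues nor singular continuous spectrum in $(1/4,\infty)$. The Eisenstein series continue to the critical line and define a unitary Fourier transform.
\item[(III)] If both projections of $\Gamma$ to $G$ are injective and convex co-compact, the resolvent on $\Hs$ continues meromorphically to $\C$, and $\Box$ has no singular continuous spectrum at all.
\end{enumerate}

Item (II) is the main result. We obtain it from an elliptic operator on a hyperbolic surface, with coefficients in a flat bundle of infinite rank that depends on the spectral parameter. Local compactness fails for this operator. We therefore apply compactness only to scalar inequalities on $\HH$, written in a form that can be integrated over the fiber.

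\subsection{Main results}

Throughout the paper, $\Gamma\subset G\times G$ is a finitely generated, torsion-free, non-abelian discrete subgroup acting properly discontinuously on $\AdS_3$. Let $j,\rho:\Gamma\to G$ be its two projections. After exchanging them if necessary, $j$ is injective with discrete image, and there is a $(j,\rho)$-equivariant map $\HH\to\HH$ with Lipschitz constant less than $1$ (Proposition \ref{prop:GK}). We put $\Sigma:=j(\Gamma)\backslash\HH$. The manifold $M$ has infinite volume exactly when $\Sigma$ has a funnel (Lemma \ref{lem:volume}). The group $\rho(\Gamma)$ may be dense in $G$.

We view $\HH$ as the unit disk with origin $o$, boundary $\Sph^1$ and Poisson kernel $P(y,b)=(1-|y|^2)/|y-b|^2$. The circle carries its rotation invariant probability measure. We write $\mu(g)=d(o,go)$, $\mu_j=\mu\circ j$, $\mu_\rho=\mu\circ\rho$, and we use the spectral parameters
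\[
z\in\C,\qquad s:=\tfrac12+z,\qquad s(1-s)=\tfrac14-z^2 .
\]

\subsubsection{Splitting of $L^2(M)$}
The circles $\{g\in G\,|\,gy=x\}$, for $(x,y)\in\HH\times\HH$, are the timelike geodesics of $\AdS_3$. Superposing them, we associate to $\psi\in\CT(\HH\times\HH)$ the functions
\begin{equation}\label{def:v}
J\psi(g):=\int_\HH\psi(gy,y)\,dy\in \CT(G),\qquad v_\psi(g):=\sum_{\gamma\in\Gamma}J\psi(\gamma\cdot g)\in\CT(M).
\end{equation}
Let $\Hs\subset L^2(M)$ be the closure of the space of all $v_\psi$, and let $\Hd:=\Hs^\perp$. Define
\[
\delta_\Gamma:=\inf\Big\{s\in\R\ \Big|\ \sum_{\gamma\in\Gamma}e^{-s\mu_j(\gamma)-(1-s)\mu_\rho(\gamma)}<\infty\Big\}.
\]
This number is at most the critical exponent of $j(\Gamma)$. Our first result prepares the other two.

\begin{introthm}\label{thm:1}
The operator $\Box$ is essentially self-adjoint on $\CT(M)$, and the splitting $L^2(M)=\Hd\oplus\Hs$ reduces it. The space $\Hd$ is a Hilbert sum of eigenspaces with eigenvalues in $\{-n(n-1)\,|\,n\geq1\}$.

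If $\delta_\Gamma>1/2$, the bottom of the spectrum of $\Box|_{\Hs}$ is $\delta_\Gamma(1-\delta_\Gamma)$. If $\delta_\Gamma\leq1/2$, this spectrum is contained in $[1/4,\infty)$, and if $\delta_\Gamma<1/2$, then $1/4$ is not an eigenvalue.
\end{introthm}

\subsubsection{Eisenstein series and Plancherel formula}
Assume that $M$ has infinite volume. The domain of discontinuity of $j(\Gamma)$ in $\Sph^1$ has a fundamental domain $D$ consisting of one arc for each funnel. Then $\TT:=D\times\Sph^1$ is a subset of the conformal boundary $\pl\AdS_3=\Sph^1\times\Sph^1$, and it represents one torus at infinity of $M$ for each funnel. For $(\xi,b)\in\TT$ and large $\Re z$ we set
\begin{equation}\label{def:E0}
\mc E_0(z)\psi(\xi,b):=\sum_{\gamma\in\Gamma}\iint\psi(x,y)\,P(j(\gamma)x,\xi)^s\,P(\rho(\gamma)y,b)^s\,dx\,dy .
\end{equation}
Let $\Gamma_1,\dots,\Gamma_{n_c}$ be cyclic subgroups representing the cusps of $\Sigma$. Let $r_i$ be the Busemann function which increases into the $i$-th cusp and vanishes on its horocycle of length $1$. The group $\rho(\Gamma_i)$ fixes a point $p_i\in\HH$ (Lemma \ref{lem:cusp}). Let $\Pi_i$ be the orthogonal projection onto the space $\mc K_i\subset L^2(\Sph^1)$ of $\rho(\Gamma_i)$-invariant half-densities, and set
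\begin{equation}\label{def:Ei}
\mc E_i(z)\psi:=\sum_{\gamma\in\Gamma_i\backslash\Gamma}\Pi_i\iint\psi(x,y)\,e^{s\,r_i(j(\gamma)x)}\,P(p_i,\cdot)^{-z}P(\rho(\gamma)y,\cdot)^s\,dx\,dy\ \in\mc K_i .
\end{equation}

\begin{introthm}\label{thm:2}
Assume that $M$ has infinite volume.
\begin{enumerate}[leftmargin=*]
\item The spectrum of $\Box$ contains $[1/4,\infty)$. In $(1/4,\infty)$ it is purely absolutely continuous, of infinite multiplicity.
\item The series $\mc E_0(z)\psi\in L^2(\TT)$ and $\mc E_i(z)\psi\in\mc K_i$ extend holomorphically to a connected open subset $\mc U$ of the quadrant $\{\Re z>0,\ \Im z>0\}$. The set $\mc U$ contains the intersection of the quadrant with a neighborhood of $i(0,\infty)$. The series have weak limits $\mc E_0(i\la)\psi$ and $\mc E_i(i\la)\psi$ at every point $i\la$, $\la>0$.
\item For every bounded Borel function $h$ vanishing on $(-\infty,1/4]$,
\begin{equation}\label{eq:Plancherel}
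\cjg h(\Box)v_\psi,v_\psi\cjd=\frac1{2\pi}\int_0^\infty h(\tfrac14+\la^2)\Big(\la\tanh(\pi\la)\|\mc E_0(i\la)\psi\|^2+\sum_{i=1}^{n_c}\|\mc E_i(i\la)\psi\|^2\Big)d\la .
\end{equation}
The map $1_{(1/4,\infty)}(\Box)v_\psi\mapsto(\mc E_0\psi,\dots,\mc E_{n_c}\psi)$ extends to a unitary operator from the range of $1_{(1/4,\infty)}(\Box)$ \emph{onto}
\[
L^2\Big(\R_+,\frac{\la\tanh(\pi\la)\,d\la}{2\pi};L^2(\TT)\Big)\oplus\bigoplus_{i=1}^{n_c}L^2\Big(\R_+,\frac{d\la}{2\pi};\mc K_i\Big),
\]
which conjugates $\Box$ to multiplication by $1/4+\la^2$.
\end{enumerate}
\end{introthm}

If $\delta_\Gamma<1/2$, Theorem \ref{thm:1} shows that this transform is defined on all of $\Hs$.

\subsubsection{Anosov groups}
For an open set of groups we can also describe the interval $[0,1/4]$, whatever the value of $\delta_\Gamma$. Let $R_\Box(z):=(\Box|_{\Hs}-\frac14+z^2)^{-1}$ for $\Re z>0$, $z\notin\R$.

\begin{introthm}\label{thm:3}
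Assume that $\Gamma$ is free and that $j$ and $\rho$ are both injective and convex co-compact. Then the functions $\cjg R_\Box(z)v_\psi,v_{\psi'}\cjd$ extend meromorphically to $z\in\C$, with poles in a locally finite set independent of $\psi,\psi'$. The spectrum of $\Box|_{\Hs}$ below $1/4$ consists of finitely many eigenvalues of finite multiplicity. In particular, $\Box$ has no singular continuous spectrum.
\end{introthm}

\subsection{Related results, comments and open questions}

When $\rho$ is trivial, $L^2(M)=L^2(j(\Gamma)\backslash G)$ and our results are classical. When $\rho$ has bounded image, $M$ is standard, and self-adjointness is proved in \cite{KK2}. For non-standard quotients, the earlier results that we know of concern the eigenvalues $-n(n-1)$. They occur for all large $n$ by \cite{KK1} and \cite{GK}; see \cite{Kan} for some infinitely generated groups. (These references use the opposite sign for $\Box$.) Continuous spectrum on certain compact standard quotients of other symmetric spaces was found in \cite{MO}.

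Delarue, Guillarmou and Monclair \cite{DGM} studied the quasi-Fuchsian anti-de Sitter manifolds, which are incomplete. They constructed a meromorphic inverse of the Klein--Gordon operator by periodizing a Green function and expanding it into Poincar\'e series, and we use this expansion in Section \ref{sec:Anosov}. Poincar\'e series of Anosov groups in several variables are continued in \cite{GLW}. For free groups we give a short direct argument, based on Ruelle's transfer operators on holomorphic functions \cite{Rue}.

The deduction of self-adjointness from a wave group that preserves a space of test functions follows Chernoff \cite{Che}. Scattering theory on hyperbolic surfaces with finite-dimensional unitary twists is developed in \cite{DFP}. Excluding embedded spectrum by a boundary pairing and unique continuation from one expanding end is a classical scheme \cite{LP,Bor}, and quantitative versions appear in \cite{CV,Kum}. Here we need it for twists of infinite rank, which cease to be unitary as soon as $z$ leaves the critical line.

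Several questions remain open. Our proof of Theorem \ref{thm:2} needs a funnel, so we do not determine the spectral type in finite volume. We do not describe the spectrum in $(0,1/4]$ when $\delta_\Gamma\geq1/2$ and the hypotheses of Theorem \ref{thm:3} fail. Finally, we do not treat the coverings of $\PSL(2,\R)$, for which the functions on $\HH\times\HH$ would have to be replaced by sections of line bundles.

\subsection{Structure of the paper}
Section \ref{sec:geometry} collects formulas on $\HH$ and the geometry of $\Gamma$. In Section \ref{sec:Box} we identify $R_\Box(z)$ with a Poincar\'e series on $\HH\times\HH$, up to an entire function, and prove Theorem \ref{thm:1}. Section \ref{sec:twisted} expresses this series through a twisted resolvent on $\Sigma$ and proves a limiting absorption principle for it, the key estimate being Proposition \ref{prop:apriori}. Theorem \ref{thm:2} is deduced in Section \ref{sec:Eisenstein}, and Theorem \ref{thm:3} is proved in Section \ref{sec:Anosov}.

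\section{Geometry of \texorpdfstring{$\AdS_3$}{anti-de Sitter space} and its complete quotients}\label{sec:geometry}

\subsection{Kernels on the hyperbolic plane}
The facts in this subsection are standard; see \cite[Introduction, \S4]{Hel}, \cite[Chapter 4]{Bor} and \cite[Lemma 2.1]{GZ}. The Green function of $\Delta-\frac14+z^2$ and the spherical function are the following functions of the distance $r$:
\begin{equation}\label{eq:Qphi}
Q_z(r)=\frac1{2\pi}\int_r^\infty\frac{e^{-zt}\,dt}{\sqrt{2\cosh t-2\cosh r}},\qquad
\varphi_z(r)=\frac1\pi\int_{-r}^r\frac{e^{-zt}\,dt}{\sqrt{2\cosh r-2\cosh t}} .
\end{equation}
We abbreviate $Q_z(x,x')=Q_z(d(x,x'))$, and likewise for $\varphi_z$. We write $Q_z*$ for the associated integral operator. For $\Re z\geq\sigma\geq0$, formula \eqref{eq:Qphi} gives
\begin{equation}\label{eq:bounds}
|Q_z(r)|\leq e^{-(\Re z-\sigma)r}Q_\sigma(r),\qquad |\varphi_z(r)|\leq e^{(\Re z-\sigma) r}\varphi_\sigma(r).
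\end{equation}
For $r\geq1$ and $\sigma>0$ one has $Q_\sigma(r)\asymp e^{-(\sigma+1/2)r}$ and $\varphi_\sigma(r)\asymp e^{(\sigma-1/2)r}$, while $Q_0(r)\asymp e^{-r/2}$ and $\varphi_0(r)\asymp re^{-r/2}$. For $r>0$,
\begin{equation}\label{eq:expansion}
Q_z(r)=\sum_{k\geq0}q_k(z)(\cosh r)^{-s-2k},\qquad q_k(z)=\frac{2^{-s-2k-1}\,\Gamma(s+2k)}{\sqrt\pi\,\Gamma(s+\frac12+k)\,k!}.
\end{equation}
The $q_k$ grow at most polynomially in $k$, locally uniformly in $z$ away from their poles. The function $\cbf(z):=2^sq_0(z)$ has no zero in $\Re z\geq0$, and $|\cbf(i\la)|^2=\tanh(\pi\la)/(4\pi\la)$. We shall also use
\begin{equation}\label{eq:phi}
\varphi_z=2\cot(\pi z)(Q_{-z}-Q_z),\qquad \varphi_z(y,y')=\int_{\Sph^1}P(y,b)^{\frac12-z}P(y',b)^{\frac12+z}\,db .
\end{equation}
The Plancherel measure of the spherical transform is $(2\pi)^{-1}\la\tanh(\pi\la)\,d\la$ on $\R_+$. Finally, for $\Re s\geq1/2$ the Poisson transform $g\mapsto\int P(\cdot,b)^sg(b)\,db$ is injective on $L^1(\Sph^1)$.

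\subsection{Discontinuous groups}
We rely on the following description of $\Gamma$.

\begin{prop}[{\cite{KR}, \cite{Kas}, \cite[Theorem 1.8]{GK}}]\label{prop:GK}
After possibly exchanging the two factors of $G\times G$, the representation $j$ is injective with discrete image, and there are $c<1$ and a $c$-Lipschitz map $f:\HH\to\HH$ with $f(j(\gamma)x)=\rho(\gamma)f(x)$ for all $\gamma\in\Gamma$, $x\in\HH$.
\end{prop}

The exchange is realized by the isometry $g\mapsto g^{-1}$. The proposition implies
\begin{equation}\label{eq:domination}
\mu_\rho(\gamma)\leq c\,\mu_j(\gamma)+C,\qquad \#\{\gamma\in\Gamma\,|\,\mu_j(\gamma)\leq T\}\leq Ce^T .
\end{equation}

The surface $\Sigma$ is the union of a compact set and of finitely many funnels and cusps. Each end is the part $\{r\geq0\}$ of a cylinder $j(\Gamma')\backslash\HH$, where $\Gamma'\subset\Gamma$ is cyclic. Here $(r,\theta)\in\R^2$ are coordinates on $\HH$ in which the metric and a generator of $j(\Gamma')$ are
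\[
dr^2+\cosh^2(r)\,d\theta^2,\quad\theta\mapsto\theta+\ell\quad\text{(funnel)},\qquad
dr^2+e^{-2r}d\theta^2,\quad\theta\mapsto\theta+1\quad\text{(cusp)}.
\]
We denote by $\Sigma_R$ the compact set obtained by removing $\{r>R\}$ from every end.

\begin{lemma}\label{lem:volume}
The manifold $M$ has infinite volume if and only if $\Sigma$ has a funnel.
\end{lemma}
\begin{proof}
Following \cite{GK}, let $\varpi(g)$ be the fixed point of the contraction $g\circ f$. Then $\varpi(\gamma\cdot g)=j(\gamma)\varpi(g)$ and
\[
(1-c)\,d(x,\varpi(g))\leq d(x,gf(x))\leq(1+c)\,d(x,\varpi(g)).
\]
We normalize the Haar measure so that $g\mapsto go$ pushes it to the area. Then $\{g\,|\,d(x,gy)\leq r\}$ has the measure of a disk of radius $r$. Hence the image of the Haar measure under $\varpi$ lies between $(1-c)^2$ and $(1+c)^2$ times the area, and the volume of $M$ is comparable to the area of $\Sigma$.
\end{proof}

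\begin{lemma}[{cf.\ \cite{GK}}]\label{lem:cusp}
Each group $\rho(\Gamma_i)$ fixes a point $p_i\in\HH$. In Proposition \ref{prop:GK} one can arrange that, for some $R_*\geq0$, one has $f=p_i$ on $\{r_i\geq R_*\}$ for all $i$.
\end{lemma}
\begin{proof}
If $\gamma$ generates $\Gamma_i$, then $\mu_\rho(\gamma^n)\leq2c\log n+C$. As $c<1$, the element $\rho(\gamma)$ is neither parabolic nor hyperbolic, so it has a fixed point $p_i$. By periodicity, $d(f(\cdot),p_i)\leq A$ on $\{r_i=0\}$ for some $A$. Let $0<\eta<1-c$. On $\{r_i\geq0\}$, replace $f(x)$ by its nearest point projection to the disk of center $p_i$ and radius $\max(0,A-\eta r_i(x))$, and extend this modification equivariantly. The new map is $(c+\eta)$-Lipschitz and equals $p_i$ for $r_i\geq A/\eta$.
\end{proof}

From now on $f$ is as in Lemma \ref{lem:cusp}, and $\sigma_0:=2/(1-c)$.

\section{Pseudo-Riemannian Laplacian and Poincar\'e series}\label{sec:Box}

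The map $J$ of \eqref{def:v} is $G\times G$-equivariant. The Casimir operator is bi-invariant and invariant under inversion, and $J\psi(g)=\int\psi(x,g^{-1}x)\,dx$. Therefore
\begin{equation}\label{eq:intertwine}
\Box J=J\Delta_x=J\Delta_y .
\end{equation}

\subsection{The resolvent in terms of a Poincar\'e series}
For $\psi,\psi'\in\CT(\HH\times\HH)$ put
\[
m_0(z;\psi,\psi'):=\int_{\HH^4}Q_z(x,x')\,\varphi_z(y,y')\,\psi(x',y')\,\overline{\psi'(x,y)},\qquad
m(z;\psi,\psi'):=\sum_{\gamma\in\Gamma}m_0(z;\gamma\psi,\psi'),
\]
where $\HH^4$ stands for four copies of $\HH$ and $\gamma\psi(x,y)=\psi(j(\gamma)^{-1}x,\rho(\gamma)^{-1}y)$. Replacing $\psi$ by $\Delta_y\psi$ multiplies $m_0$ by $\frac14-z^2$. Together with \eqref{eq:bounds} and \eqref{eq:domination}, this gives a number $T>0$ such that, for all $N$,
\[
|m_0(z;\gamma\psi,\psi')|\leq C_N(1+|z|)^{-N}e^{(T-(1-c)\mu_j(\gamma))\Re z},\qquad\Re z\geq0 .
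\]
Hence the series $m$ converges for $\Re z\geq\sigma_0$, where
\begin{equation}\label{eq:mbound}
|m(z;\psi,\psi')|\leq C_N(1+|z|)^{-N}e^{T\Re z}.
\end{equation}

\begin{lemma}\label{lem:product}
One has $\displaystyle\cjg v_\psi,v_{\psi'}\cjd_{L^2(M)}=\frac1{\pi i}\int_{\Re z=\sigma_0}z\,m(z;\psi,\psi')\,dz$.
\end{lemma}
\begin{proof}
The left-hand side is $\sum_\gamma\cjg J(\gamma\psi),J\psi'\cjd_{L^2(G)}$, so it suffices to prove the formula for the trivial group. By continuity we may take $\psi=\psi_1\otimes\psi_2$ and $\psi'=\psi_1'\otimes\psi_2'$. Then
\[
\cjg J\psi,J\psi'\cjd=\iint A(d(y,y'))\,\psi_2(y')\overline{\psi_2'(y)}\,dy\,dy',\qquad
A(d(y,y')):=\int_G\psi_1(gy')\overline{\psi_1'(gy)}\,dg .
\]
The radial function $A$ is smooth with compact support. Its spherical transform is
\[
\iint\varphi_{i\la}(x,x')\,\psi_1(x')\overline{\psi_1'(x)}\,dx\,dx'.
\]
We insert the inversion formula for $A$. By \eqref{eq:phi},
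\[
\frac{\la\tanh(\pi\la)}{2\pi}\varphi_{i\la}(x,x')=\frac{i\la}{\pi}\big(Q_{i\la}-Q_{-i\la}\big)(x,x').
\]
This gives $\cjg J\psi,J\psi'\cjd=\frac1{\pi i}\int_{i\R}z\,m_0(z;\psi,\psi')\,dz$, and we shift the contour.
\end{proof}

\begin{prop}\label{prop:resolvent}
The operator $\Box$ with domain $\{v_\psi\}$ is essentially self-adjoint in $\Hs$. Its resolvent satisfies
\begin{equation}\label{eq:mR}
m(z;\psi,\psi')=\cjg R_\Box(z)v_\psi,v_{\psi'}\cjd+H(z),\qquad\Re z>\sigma_0,\ z\notin\R,
\end{equation}
where $H$ is entire and even. If $\psi=\psi'$, then $H$ is real on $i\R$.
\end{prop}
\begin{proof}
The wave propagator $C(t):=\cos(t\sqrt{\Delta_y-1/4})$ preserves $\CT(\HH\times\HH)$. Applying it to either argument of $m$ multiplies $m$ by $\cosh(tz)$. Put $v(t):=v_{C(t)\psi}$. By \eqref{eq:intertwine},
\[
v''=-(\Box-\tfrac14)v,\qquad v(0)=v_\psi,\qquad v'(0)=0 .
\]
Lemma \ref{lem:product} and \eqref{eq:mbound} give $\|v(t)\|\leq Ce^{\sigma_0|t|}$. The same bound holds for $\Box v(t)$, which has the same form. For $\Re z>\sigma_0$ the vector $z^{-1}\int_0^\infty e^{-tz}v(t)\,dt$ therefore lies in the domain of the closure, and $\Box-\frac14+z^2$ maps it to $v_\psi$. So $\Box-\frac14+z^2$ has dense range for values of $z^2$ in both open half-planes. This proves essential self-adjointness.

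Next, let
\[
\Phi(t):=\frac1{2\pi i}\int_{\Re z=\sigma_0}z\,e^{tz}m(z;\psi,\psi')\,dz .
\]
By \eqref{eq:mbound}, $\Phi$ vanishes for $t<-T$ and $z\,m(z;\psi,\psi')=\int_{-T}^\infty e^{-tz}\Phi(t)\,dt$. By Lemma \ref{lem:product}, $\cjg v(t),v_{\psi'}\cjd=\Phi(t)+\Phi(-t)$. Taking the Laplace transform over $t>0$ gives \eqref{eq:mR} with
\[
H(z)=\frac1z\int_{-T}^0(e^{-tz}-e^{tz})\Phi(t)\,dt .
\]
If $\psi=\psi'$, the other two terms of \eqref{eq:mR} commute with complex conjugation of $z$. Hence so does $H$, and since $H$ is even it is real on $i\R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
For $\phi\in C_c(G)$ let $\phi_\Gamma\in L^2(M)$ be its periodization. We say that $\phi$ has type $l\in\Z$ if right translation by the rotation of angle $\theta$ about $o$ multiplies it by $e^{il\theta}$. Put $w_l(X):=\prod_{n=1}^{|l|}(X+n(n-1))$.

\begin{lemma}\label{lem:type}
If $\phi\in\CT(G)$ has type $l$, then $w_l(\Box)\phi_\Gamma\in\Hs$.
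\end{lemma}
\begin{proof}
A function of type $0$ has the form $g\mapsto\psi_1(go)$. Its right translate by $h\in G$ is the limit of $J(\psi_1\otimes\psi_2)$ as $\psi_2$ tends to the Dirac mass at $ho$. Hence the periodizations of its right translates lie in $\Hs$, and so do those of its derivatives along left-invariant vector fields. There are complex left-invariant vector fields $E_\pm$ which shift the type by $\pm1$ and satisfy $E_\pm E_\mp=\Box+l(l\mp1)$ on functions of type $l$. For $\pm l\geq0$ we get $w_l(\Box)\phi=E_\pm^{|l|}E_\mp^{|l|}\phi$, and $E_\mp^{|l|}\phi$ has type $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $A$ be the closure of $\Box|_{\CT(M)}$. Let $A_{\rm s}\subset A$ be the self-adjoint operator of Proposition \ref{prop:resolvent}, and let $\pi_{\rm s},\pi_{\rm d}$ be the orthogonal projections onto $\Hs,\Hd$. For $u\in\CT(M)$ we have $\cjg\pi_{\rm s}u,\Box v_\psi\cjd=\cjg\pi_{\rm s}\Box u,v_\psi\cjd$. Thus $\pi_{\rm s}u$ is in the domain of $A_{\rm s}$, with image $\pi_{\rm s}\Box u$. Consequently $\pi_{\rm d}u$ is in the domain of $A$ and $A\pi_{\rm d}u=\pi_{\rm d}\Box u$.

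By Lemma \ref{lem:type}, $w_l(A)\pi_{\rm d}\phi_\Gamma=0$ if $\phi$ has type $l$. The roots of $w_l$ are simple, so $\pi_{\rm d}\phi_\Gamma$ is a finite sum of eigenvectors of $A$ in $\Hd$, with eigenvalues $-n(n-1)$. These vectors span a dense subspace of $\Hd$. Therefore the closed symmetric operator $A$ extends the direct sum of $A_{\rm s}$ and a diagonal self-adjoint operator on $\Hd$. It is thus equal to this sum.

For real $z>0$, the $\gamma$-th term of $m(z;\psi,\psi)$ is $O(e^{-s\mu_j(\gamma)-(1-s)\mu_\rho(\gamma)})$. It is bounded below by a multiple of the same quantity if $\psi\geq0$ and $\psi\neq0$. By \eqref{eq:bounds}, $m$ is holomorphic in $\Re z>\max(0,\delta_\Gamma-\frac12)$. Identity \eqref{eq:mR} and Stone's formula give the stated lower bounds on the spectrum.

Suppose that $\delta_\Gamma>1/2$, and take $\psi\geq0$, $\psi\neq0$. By \eqref{eq:Qphi} and \eqref{eq:domination}, $m$ is the Laplace transform of a positive measure on a half-line, with abscissa of convergence $\delta_\Gamma-\frac12$. By Landau's theorem it is singular at this point. Hence $\delta_\Gamma(1-\delta_\Gamma)$ is in the spectrum.

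If $\delta_\Gamma<1/2$, then $\sum(1+\mu_\rho)e^{-(\mu_j+\mu_\rho)/2}<\infty$ by \eqref{eq:domination}. By \eqref{eq:bounds} with $\sigma=0$, the function $m$ stays bounded as $z\to0$ in $\Re z>0$. So no spectral measure has an atom at $1/4$.
\end{proof}

\section{The twisted resolvent on \texorpdfstring{$\Sigma$}{the surface}}\label{sec:twisted}

In this section and the next, $\Sigma$ has at least one funnel.

\subsection{A family of elliptic operators}
The principal series representation $\pi_z$ acts on $L^2(\Sph^1)$ by
\[
\pi_z(g)w(b)=|(g^{-1})'(b)|^{\frac12+z}\,w(g^{-1}b).
\]
It is unitary for $z\in i\R$. Let $\Lb$ be the Hilbert space of functions $U:\HH\to L^2(\Sph^1)$ with $U(j(\gamma)x)=\pi_0(\rho(\gamma))U(x)$ whose pointwise norm is square integrable on $\Sigma$. Let $\Hb^{\pm1}$ be the associated Sobolev spaces. Define
\[
\tau(x,b):=\log P(f(x),b),\qquad\abf:=d_x\tau,\qquad\text{so that }|\abf|\leq c .
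\]
Since $P(gy,b)=P(y,g^{-1}b)|(g^{-1})'(b)|$, the form $\abf$ is $\Gamma$-invariant, and $U$ is $\pi_0\circ\rho$-equivariant exactly when
\[
u:=e^{z\tau}U
\]
is $\pi_z\circ\rho$-equivariant. The letters $U$ and $u$ will always be related in this way. Let
\[
\Pbf(z):=e^{-z\tau}(\Delta_x-\tfrac14+z^2)e^{z\tau}:\Hb^1\to\Hb^{-1}.
\]
This operator is a polynomial in $z$, defined by the form
\[
B_z(U,V):=\int_\Sigma\Big(\cjg dU+z\abf U,\,dV-\bar z\abf V\cjd+(z^2-\tfrac14)\cjg U,V\cjd\Big).
\]
The form becomes coercive after adding a large constant. Hence $\Pbf(z)$ is invertible if and only if the associated closed operator in $\Lb$ is, and a locally uniform bound on one inverse gives such a bound on the other. The integrand of $B_z(U,U)$ is
\begin{equation}\label{eq:integrand}
|dU|^2-\tfrac14|U|^2+2iz\Im\cjg\abf U,dU\cjd+z^2\big(|U|^2-|\abf U|^2\big).
\end{equation}
We use the same notation on the cylinders that model the ends.

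\begin{lemma}\label{lem:invertible}
1) On $\Sigma$, the operator $\Pbf(z)$ is invertible if $\Re z>0$ and $|z|>\la_0:=\frac12(1-c^2)^{-1/2}$.

2) On $\Sigma$ for $\Re z>\sigma_0$, and on each cylinder for $\Re z>0$, the operator $\Pbf(z)$ is invertible and $\Pbf(z)^{-1}F=e^{-z\tau}Q_z*(e^{z\tau}F)$ for $F\in\Lb$.
\end{lemma}
\begin{proof}
1) By \eqref{eq:integrand},
\[
\Re\big(\bar zB_z(U,U)\big)\geq\Re z\,\Big(\|dU\|^2+\big((1-c^2)|z|^2-\tfrac14\big)\|U\|^2\Big),
\]
and we apply the Lax--Milgram lemma.

2) Let $U:=e^{-z\tau}Q_z*(e^{z\tau}F)$ and $\sigma:=(1-c)\Re z$. As $\tau(\cdot,b)$ is $c$-Lipschitz, \eqref{eq:bounds} gives the pointwise bound $|U|\leq Q_\sigma*|F|$. The number $\frac14-\sigma^2$ lies below the spectrum of the scalar Laplacian. Indeed it is negative in the first case, and the spectrum of a cylinder is $[1/4,\infty)$. Hence $U\in\Lb$. It solves $\Pbf(z)U=F$ locally, and Caccioppoli's inequality gives $U\in\Hb^1$. Thus $\Pbf(z)$ is surjective as an operator in $\Lb$. Its adjoint is obtained by replacing $(z,\tau)$ by $(\bar z,-\tau)$, so it is surjective too.
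\end{proof}

For $\psi\in\CT(\HH\times\HH)$ we define a section with compact support in $\Sigma$, entire in $z$, by
\begin{equation}\label{def:W}
W_\psi(z)(x,b):=e^{-z\tau(x,b)}\sum_{\gamma\in\Gamma}\int_\HH(\gamma\psi)(x,y)P(y,b)^{\frac12+z}\,dy .
\end{equation}
Lemma \ref{lem:invertible}, the second formula in \eqref{eq:phi} and unfolding give
\begin{equation}\label{eq:mP}
m(z;\psi,\psi')=\cjg\Pbf(z)^{-1}W_\psi(z),W_{\psi'}(-\bar z)\cjd_\Lb,\qquad\Re z>\sigma_0 .
\end{equation}

\subsection{Two scalar inequalities}
In this subsection all functions are complex valued, and $z$ ranges over a compact subset of $\{\Re z\geq0\}$. Constants are uniform in $z$.

\begin{lemma}\label{lem:interior}
Let $O_0\Subset O_1\Subset O_2$ be disks in $\HH$. For every $\eta>0$ there is $C_\eta$ such that
\[
\|u\|^2_{H^1(O_1)}\leq\eta\|u\|^2_{L^2(O_2)}+C_\eta\Big(\|u\|^2_{L^2(O_0)}+\|(\Delta-\tfrac14+z^2)u\|^2_{L^2(O_2)}\Big).
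\]
\end{lemma}
\begin{proof}
Otherwise there are $z_n\to z$ and functions $u_n$ of norm $1$ in $H^1(O_1)$, bounded in $L^2(O_2)$, for which the last two norms tend to $0$. By elliptic regularity a subsequence converges in $H^1(O_1)$. The limit is a non-zero eigenfunction that vanishes on $O_0$, which contradicts real analyticity.
\end{proof}

Now use the coordinates $(r,\theta)$ of a funnel, and let $\xi(\theta)\in\Sph^1$ be the limit of the point $(r,\theta)$ as $r\to+\infty$. For $R\geq0$, let $\mathsf X$ be the space of functions $F$ on the strip $S:=\{R\leq r\leq R+1\}\subset\HH$ with
\[
\|F\|_{\mathsf X}^2:=\int_S|F|^2e^{-|\theta|/2}<\infty .
\]

\begin{lemma}\label{lem:funnel}
Let $F\in\mathsf X$ and $u=Q_z*F$.

1) For $r\geq R+2$ one has $u=e^{-sr}\tilde u(e^{-r},\theta)$, where $\tilde u$ is real analytic on $[0,e^{-R-2}]\times\R$. Its $C^1$-norm on any compact set is $O(\|F\|_{\mathsf X})$, and
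\begin{equation}\label{def:alpha}
\alpha(\theta):=\tilde u(0,\theta)=\cbf(z)\,|\xi'(\theta)|^s\int_SP(x',\xi(\theta))^sF(x')\,dx' .
\end{equation}

2) Let $O_0\Subset\{r>R+2\}$ be a disk. For every $\eta>0$ there is $C_\eta$ such that
\[
\|u\|^2_{L^2(O_0)}\leq\eta\|F\|_{\mathsf X}^2+C_\eta\|\alpha\|^2_{L^2(0,\ell)} .
\]
\end{lemma}
\begin{proof}
1) Put $\varrho=e^{-r}$. For $x=(r,\theta)$ and $x'=(r',\theta')\in S$ we have $\cosh d(x,x')=N/(2\varrho)$, with
\[
N=(1+\varrho^2)\cosh r'\cosh(\theta-\theta')-(1-\varrho^2)\sinh r'\asymp e^{|\theta-\theta'|}.
\]
By \eqref{eq:expansion},
\[
e^{sr}Q_z(x,x')=2^sN^{-s}\sum_kq_k(z)(2\varrho/N)^{2k},\qquad\text{where }2\varrho/N\leq1/\cosh1 .
\]
This kernel extends holomorphically in $(\varrho,\theta)$ to a complex neighborhood independent of $x'$. There it is $O(e^{-|\theta-\theta'|/2})$, which can be paired with $F\in\mathsf X$. At $\varrho=0$ one has $N^{-1}=|\xi'(\theta)|P(x',\xi(\theta))$.

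2) We first show that if $\alpha=0$ on $(0,\ell)$, then $u=0$ for $r\geq R+2$. Write $u=\sum_{n\geq0}\varrho^{s+n}\alpha_n(\theta)$, with $\alpha_0=\alpha$. We have
\[
\Delta=-\pl_r^2-\tanh(r)\pl_r-\cosh(r)^{-2}\pl_\theta^2 .
\]
So the equation $\Delta u=s(1-s)u$ expresses $n(n+2z)\alpha_n$ through $\alpha_0,\dots,\alpha_{n-1}$ and their derivatives. Thus all $\alpha_n$ vanish on $(0,\ell)$, and $\tilde u=0$ by analyticity.

The maps $F\mapsto u|_{O_0}$ and $F\mapsto\alpha|_{(0,\ell)}$ are Hilbert--Schmidt and depend continuously on $z$ in norm. If the inequality failed, we could find $z_n\to z$ and unit vectors $F_n$ converging weakly, with $\|u_n\|^2_{L^2(O_0)}\geq\eta$ and with coefficients $\alpha$ tending to $0$. The limit would contradict the previous paragraph.
\end{proof}

\subsection{Outgoing solutions}
Fix $R\geq R_*+1$ and a compact interval $I\subset(0,\infty)$. We consider
\[
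z=\eps+i\la,\qquad0\leq\eps\leq\tfrac18,\quad\la\in I .
\]
Let $W\in\Lb$ be supported in $\Sigma_R$, and let $U\in\Hb^1_{\rm loc}$ solve $\Pbf(z)U=W$. We write
\[
\mc N:=\|U\|_{\Hb^1(\Sigma_{R+2})}.
\]

Let $\chi(r)$ be a smooth function equal to $0$ for $r\leq R$ and to $1$ for $r\geq R+1$. In the coordinates of a funnel, $F:=[\Delta,\chi]u$ is supported in $S$. On $S$ we have $|\tau|\leq C+|\theta|$, and the pointwise norm of $U$ is periodic in $\theta$. Since $2\eps\leq1/4$, it follows that
\begin{equation}\label{eq:FX}
\int_{\Sph^1}\|F(\cdot,b)\|_{\mathsf X}^2\,db\leq C\mc N^2 .
\end{equation}
For the same reason, the map $U|_{\Sigma_{R+2}}\mapsto F\in L^2(\Sph^1;\mathsf X)$ depends continuously on $z$ in norm.

In a cusp we have $\abf=0$ for $r\geq R$. The holonomy lies in a compact group, so it has an orthonormal basis of eigenvectors. We obtain an orthogonal expansion
\[
U=e^{r/2}\sum_kv_k(r)e^{i\nu_k\theta}e_k,\qquad v_k''=(\nu_k^2e^{2r}+z^2)v_k\qquad(r\geq R),
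\]
with $\nu_k\in\R$ and unit vectors $e_k\in L^2(\Sph^1)$. For the $i$-th cusp, the $e_k$ with $\nu_k=0$ form a basis of $\mc K_i$. The non-zero $\nu_k$ may accumulate at $0$.

\begin{definition}\label{def:outgoing}
The solution $U$ is \emph{outgoing} if the following two conditions hold.
\begin{itemize}[leftmargin=*]
\item In each funnel, $u=Q_z*F$ for $r\geq R+2$.
\item In each cusp, $v_k$ is a multiple of the Bessel function $K_z(|\nu_k|e^r)$ if $\nu_k\neq0$, and of $e^{-zr}$ if $\nu_k=0$.
\end{itemize}
We then denote by $\alpha$ the collection over all funnels of the coefficients \eqref{def:alpha}, each in $L^2((0,\ell)\times\Sph^1)$. We define $\beta=(\beta_i)\in\bigoplus_i\mc K_i$ by writing the sum of the terms with $\nu_k=0$ as $e^{(1/2-z)r}\beta_i$.
\end{definition}

If $\eps>0$, every solution $U\in\Hb^1$ is outgoing. In a cusp this follows from square integrability. In a funnel it follows from Lemma \ref{lem:invertible}, applied to $\chi U$ on the cylinder.

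\begin{lemma}\label{lem:flux}
Let $U$ be outgoing.

1) For every $R'$ one has $\|U\|_{\Hb^1(\Sigma_{R'})}\leq C_{R'}\mc N$.

2) For every $R'\geq R+2$,
\begin{equation}\label{eq:fluxineq}
\frac\la2\|\alpha\|^2\leq\Im\cjg W,U\cjd+\big(Ce^{-R'}+C_{R'}\eps\big)\mc N^2 .
\end{equation}

3) If $\eps=0$, then
\begin{equation}\label{eq:flux}
\Im\cjg W,U\cjd=\frac\la2\|\alpha\|^2+\la\|\beta\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
1) By interior elliptic estimates it suffices to bound the $L^2$-norm. In a funnel we use Lemma \ref{lem:funnel} and \eqref{eq:FX}. In a cusp we show that
\[
\|v_k\|_{L^2(R,R')}\leq C_{R'}\|v_k\|_{H^1(R,R+1)}
\]
uniformly in $k$. If $\nu_k^2e^{2R}\geq|z|^2$, then $|v_k|^2$ is convex and tends to $0$, so it is non-increasing. Otherwise the coefficient of the equation for $v_k$ is uniformly bounded on $[R,R']$, and Gr\"onwall's lemma applies.

2) and 3) Let $\vartheta$ equal $1$ on $\Sigma_{R'}$ and $\vartheta_0(r-R')$ in each end, where $\vartheta_0$ decreases from $1$ to $0$ on $[0,1]$. We take the imaginary part of $B_z(U,\vartheta U)=\cjg W,U\cjd$. The imaginary part of \eqref{eq:integrand} is $O(\eps)(|dU|^2+|U|^2)$. By 1), we get
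\[
\Im\cjg W,U\cjd=\int_\Sigma\int_{\Sph^1}e^{-2\eps\tau}\Im(\bar u\,\pl_ru)\,\pl_r\vartheta\ +O(C_{R'}\eps)\mc N^2 .
\]
In a funnel, for $0\leq\theta\leq\ell$, Lemma \ref{lem:funnel} gives
\[
-\Im(\bar u\,\pl_ru)\cosh r=\frac\la2e^{-2\eps r}\Big(|\alpha(\theta,b)|^2+O(e^{-r})\|F(\cdot,b)\|^2_{\mathsf X}\Big).
\]
On the part of the support of $\pl_r\vartheta$ where $0\leq\theta\leq\ell$, we have $e^{-2\eps(\tau+r)}=1+O(C_{R'}\eps)$. So the funnels contribute $\frac\la2\|\alpha\|^2$, up to the error in \eqref{eq:fluxineq}.

A cusp contributes an average over $r$ of $-\sum_k\Im(\bar v_kv_k')$. We have
\[
-\Im(\bar v_kv_k')(r)=\begin{cases}2\eps\la\int_r^\infty|v_k|^2&\text{if }\nu_k\neq0,\\ \la|v_k(r)|^2&\text{if }\nu_k=0.\end{cases}
\]
The total contribution of the cusps is thus non-negative, and it equals $\la\|\beta\|^2$ if $\eps=0$. This proves 2). Letting $R'\to\infty$ proves 3).
\end{proof}

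\begin{prop}\label{prop:apriori}
There are $\eps_0>0$ and $C$, depending on $R$ and $I$, such that every outgoing solution with $0\leq\eps\leq\eps_0$ satisfies $\mc N\leq C\|W\|$.
\end{prop}
\begin{proof}
Choose one funnel and a disk $O_0\Subset\{r>R+2\}$ in its coordinates. Choose disks $O_0\Subset O_1\Subset O_2$ such that the projection of $O_1$ covers $\Sigma_{R+2}$. For almost every $b$, the scalar function $u(\cdot,b)$ solves
\[
(\Delta-\tfrac14+z^2)u(\cdot,b)=(e^{z\tau}W)(\cdot,b).
\]
We apply Lemmas \ref{lem:interior} and \ref{lem:funnel} to it and integrate over $b$. The function $\tau$ is bounded on $O_2\times\Sph^1$. Using Lemma \ref{lem:flux} and \eqref{eq:FX}, we obtain, for all $\eta,\eta'>0$ and $R'\geq R+2$,
\begin{align*}
\mc N^2&\leq C\eta\,\mc N^2+C_\eta\big(\|u\|^2_{L^2(O_0\times\Sph^1)}+\|W\|^2\big),\\
\|u\|^2_{L^2(O_0\times\Sph^1)}&\leq C\eta'\mc N^2+C_{\eta'}\|\alpha\|^2,\\
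\|\alpha\|^2&\leq C\|W\|\,\mc N+\big(Ce^{-R'}+C_{R'}\eps\big)\mc N^2 .
\end{align*}
We choose $\eta$, $\eta'$, $R'$ and $\eps_0$, in this order, so that $\mc N^2\leq\frac12\mc N^2+C\|W\|\mc N+C\|W\|^2$.
\end{proof}

\subsection{Limiting absorption}
Consider the set of $z$ in the open first quadrant for which $\Pbf(z)$ is invertible on $\Sigma$. Let $\mc U$ be its connected component containing the points with $|z|>\la_0$.

\begin{prop}\label{prop:LAP}
Let $\la>0$. Then $\mc U$ contains all $z$ close to $i\la$ with $\Re z>0$. Suppose that the sections $W(z)$ are supported in $\Sigma_R$ and converge to $W$ in $\Lb$ as $z\to i\la$. Then $\Pbf(z)^{-1}W(z)$ converges weakly in $\Hb^1_{\rm loc}$ to the unique outgoing solution of $\Pbf(i\la)U=W$. The coefficients $(\alpha,\beta)$ converge weakly as well.
\end{prop}
\begin{proof}
Take $I$ containing $\la$ and $\la_0+1$ in its interior $I^\circ$, and let $\mc V:=(0,\eps_0)+iI^\circ$. We claim that
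\begin{equation}\label{eq:below}
\|U\|\leq C(z)\|\Pbf(z)U\|\qquad\text{for }z\in\mc V,\ U\in\Hb^1,\ \Pbf(z)U\in\Lb,
\end{equation}
with $C(z)$ locally bounded on $\mc V$.

For an end $e$, let $\Pbf_e(z)^{-1}$ be the inverse on its cylinder given by Lemma \ref{lem:invertible}. Put
\[
U_1:=\sum_e\chi(r+1)\,\Pbf_e(z)^{-1}\big(1_{\{r\geq R-1\}}\Pbf(z)U\big),\qquad U_2:=U-U_1 .
\]
Then $\Pbf(z)U_2$ is supported in $\Sigma_R$, and $\|U_1\|_{\Hb^1}+\|\Pbf(z)U_2\|\leq C(z)\|\Pbf(z)U\|$. Proposition \ref{prop:apriori} bounds $U_2$ in $\Hb^1(\Sigma_{R+2})$. In each end we have $\chi U_2=\Pbf_e(z)^{-1}[\Pbf(z),\chi]U_2$, which bounds the rest of $U_2$. This proves \eqref{eq:below}.

By \eqref{eq:below}, the set of $z\in\mc V$ where $\Pbf(z)$ is invertible is both open and closed in $\mc V$. It is non-empty by the first part of Lemma \ref{lem:invertible}. Hence $\mc V\subset\mc U$.

By Proposition \ref{prop:apriori} and Lemma \ref{lem:flux}, $\Pbf(z)^{-1}W(z)$ stays bounded in $\Hb^1_{\rm loc}$. The conditions of Definition \ref{def:outgoing} are linear and continuous in $z$, so every weak limit point is outgoing. Proposition \ref{prop:apriori} with $\eps=0$ shows that there is at most one outgoing solution. Finally, $(\alpha,\beta)$ is the image of $U|_{\Sigma_{R+2}}$ under a bounded operator that is norm continuous in $z$.
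\end{proof}

\section{Eisenstein series and the Plancherel formula}\label{sec:Eisenstein}

\subsection{Continuation of the Eisenstein series}
Let $\psi\in\CT(\HH\times\HH)$, and take $R$ so large that $W_\psi(z)$ is supported in $\Sigma_R$. For $z\in\mc U$, let $\alpha(z)$ and $\beta(z)$ be the coefficients of $U=\Pbf(z)^{-1}W_\psi(z)$. They are defined and holomorphic on all of $\mc U$, not only for $\Re z\leq1/8$. Indeed, in \eqref{def:alpha} the kernel decays like $e^{-(1/2+\Re z)|\theta'|}$, whereas the local $L^2$-norms of $F$ grow at most like $e^{c\Re z|\theta'|}$.

\begin{lemma}\label{lem:Eisenstein}
For $\Re z>\sigma_0$ the series \eqref{def:E0} and \eqref{def:Ei} converge, and
\[
\alpha(z)(\theta,b)=\cbf(z)\,|\xi'(\theta)|^s\,\mc E_0(z)\psi(\xi(\theta),b),\qquad\beta_i(z)=\frac1{2z}\,\mc E_i(z)\psi .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:invertible}, $u=Q_z*w$, where $w=e^{z\tau}W_\psi(z)$ is the sum in \eqref{def:W}. The sum of the $L^2(\Sph^1)$-norms of its terms at $x'$ is $O(e^{c\Re z\,d(o,x')})$. In the coordinates of any end, $w$ is supported in $\{r\leq R\}$.

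In a funnel, let $0\leq\theta\leq\ell$ and $r\geq R+2$. The set $\{r\leq R\}$ is convex, so $d((r,\theta),x')\geq r+d(o,x')-C$ for $x'$ in the support of $w$. By dominated convergence,
\[
\alpha(\theta)=\lim_{r\to\infty}e^{sr}u(r,\theta)=\cbf(z)|\xi'(\theta)|^s\int_\HH P(x',\xi(\theta))^sw(x')\,dx' .
\]
This is the first formula.

In the $i$-th cusp, multiplication by $P(p_i,\cdot)^{-z}$ intertwines $\pi_z$ and $\pi_0$ on the stabilizer of $p_i$. So $\Pi_iP(p_i,\cdot)^{-z}w$ is periodic in $\theta$. Moreover $\int_\R Q_z\,d\theta=(2z)^{-1}e^{(1-s)r}e^{sr'}$ for $r>r'$. It follows that
\[
\beta_i=\frac1{2z}\int_{j(\Gamma_i)\backslash\HH}e^{s\,r_i(x')}\,\Pi_iP(p_i,\cdot)^{-z}w(x')\,dx' ,
\]
with absolute convergence. Unfolding gives the second formula.
\end{proof}

Part (2) of Theorem \ref{thm:2} follows from this lemma and Proposition \ref{prop:LAP}. For the surjectivity in part (3) we need one more fact.

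\begin{lemma}\label{lem:dense}
Let $\la>0$. As $\psi$ varies, the pairs $(\alpha(i\la),\beta(i\la))$ form a dense subspace of $\bigoplus_{\rm funnels}L^2((0,\ell)\times\Sph^1)\oplus\bigoplus_i\mc K_i$.
\end{lemma}
\begin{proof}
Let $s=\frac12+i\la$. By injectivity of the Poisson transform, the functions $\int\psi_2(y)P(y,\cdot)^s\,dy$ are dense in $L^2(\Sph^1)$. Hence every $W\in\Lb$ supported in $\Sigma_R$ is a limit of sections $W_\psi(i\la)$ supported in $\Sigma_{R+1}$. By Proposition \ref{prop:apriori}, it suffices to prove density for the coefficients of the outgoing solutions with arbitrary compactly supported source.

For $\beta_i\in\mc K_i$, the section $\chi(r)e^{(1/2-i\la)r}\beta_i$ is such a solution, and its only non-zero coefficient is $\beta_i$.

For a funnel $e$, let $F_0$ be a square integrable section on its cylinder, supported in $\{R\leq r\leq R+1\}$. The section $\chi\,\Pbf_e(z)^{-1}F_0$ belongs to $\Hb^1$ on $\Sigma$. Its image under $\Pbf(z)$ is supported in $\Sigma_{R+1}$ and converges in $\Lb$ as $z\to i\la$, because the kernel and its gradient decay like $e^{-|\theta-\theta'|/2}$ along $S$. By Proposition \ref{prop:LAP}, the limit is an outgoing solution. Its only non-zero coefficient is \eqref{def:alpha} with $F=e^{i\la\tau}F_0$.

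Suppose that $g\in L^2((0,\ell)\times\Sph^1)$ is orthogonal to all these coefficients. Extend $g$ to $\theta\in\R$ equivariantly for the unitary representation $\pi_{i\la}\circ\rho$. Unfolding gives
\[
\int_\R P(x',\xi(\theta))^s\,|\xi'(\theta)|^s\,\overline{g(\theta,b)}\,d\theta=0\qquad\text{for }x'\in S\text{ and almost every }b .
\]
Since $|\xi'(\theta)|=O(e^{-|\theta|})$, the left-hand side is the Poisson transform of an integrable function. It is real analytic in $x'$, so it vanishes on $\HH$. Hence $g=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
By \eqref{eq:mR}, \eqref{eq:mP} and the connectedness of $\mc U$,
\[
\cjg R_\Box(z)v_\psi,v_\psi\cjd+H(z)=\cjg\Pbf(z)^{-1}W_\psi(z),W_\psi(-\bar z)\cjd,\qquad z\in\mc U .
\]
By Proposition \ref{prop:LAP}, the right-hand side has a limit at every point of $i(0,\infty)$, so it extends continuously to this half-line. There $-\bar z=z$ and $H$ is real. Identity \eqref{eq:flux} and Lemma \ref{lem:Eisenstein} give
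\begin{align*}
-\Im\cjg(\Box-\tfrac14-\la^2+i0)^{-1}v_\psi,v_\psi\cjd&=\frac\la2\|\alpha(i\la)\|^2+\la\|\beta(i\la)\|^2\\
&=\frac{\tanh(\pi\la)}4\|\mc E_0(i\la)\psi\|^2+\frac1{4\la}\sum_i\|\mc E_i(i\la)\psi\|^2 .
\end{align*}
Here we used the value of $|\cbf(i\la)|^2$, and that $|\xi'(\theta)|\,d\theta$ is $2\pi$ times the normalized measure on $\Sph^1$. By Stone's formula, the spectral measure of $v_\psi$ has a continuous density on $(1/4,\infty)$, and \eqref{eq:Plancherel} holds.

By Theorem \ref{thm:1}, the range of $1_{(1/4,\infty)}(\Box)$ lies in $\Hs$, where the $v_\psi$ are dense. So the spectrum in $(1/4,\infty)$ is purely absolutely continuous. Write $\mc E=(\mc E_0,\dots,\mc E_{n_c})$. Polarizing \eqref{eq:Plancherel}, we see that
\[
h(\Box)v_\psi\mapsto h(\tfrac14+\la^2)\,\mc E(i\la)\psi
\]
defines an isometry on this range, which conjugates $\Box$ to multiplication by $\frac14+\la^2$.

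Let $g$ be orthogonal to the image of this isometry. Varying $h$, we find that for almost every $\la$ the vector $g(\la)$ is orthogonal, in the weighted inner product, to $\mc E(i\la)\psi$ for all $\psi$ in a countable dense subset of $\CT(\HH\times\HH)$. By Proposition \ref{prop:apriori} the same then holds for all $\psi$. Lemma \ref{lem:dense} gives $g=0$. The isometry is therefore onto. This proves (3), and (1) follows since $L^2(\TT)$ has infinite dimension.\qed

\section{The Anosov case}\label{sec:Anosov}

In this section $\Gamma$ is free, and $j$ and $\rho$ are injective and convex co-compact. We write $d_1=d(x,j(\gamma)x')$ and $d_2=d(y,\rho(\gamma)y')$, with $x,y,x',y'$ in a compact set $\mc C\subset\HH$. Consider
\[
\mc D(s_1,s_2):={\sum_\gamma}'(\cosh d_1)^{-s_1}(\cosh d_2)^{-s_2},
\]
where the prime means that a finite subset of $\Gamma$, depending on $\mc C$, is omitted. We restrict this series to the lines
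\begin{equation}\label{eq:lines}
s_1=\tfrac12+z+2k,\qquad s_2=\tfrac12\pm z+2l\qquad(k,l\geq0\text{ integers}).
\end{equation}

\begin{lemma}\label{lem:transfer}
On each line \eqref{eq:lines}, $\mc D$ extends meromorphically to $z\in\C$ with values in $C^0(\mc C^4)$. Its poles lie in a locally finite set independent of $\mc C$. The coefficients of its polar parts are kernels in $((x,y),(x',y'))$ whose ranks are bounded independently of $\mc C$.
\end{lemma}
\begin{proof}
We use the Klein model $\HH\subset\R^2\subset\C^2$. An element $g\in G$ acts projectively, with multiplicative cocycle $\kappa_g(\zeta)=\cosh\mu(g)\,(1-\zeta\cdot g^{-1}o)$, and
\begin{equation}\label{eq:Klein}
\cosh d(x,gx')=\cosh d(o,x)\cosh d(o,x')\,\kappa_g(x')\,(1-x\cdot gx') .
\end{equation}
If $|\zeta|\leq2$ and $|1-\zeta\cdot g^{-1}o|\geq\eta$, then
\begin{equation}\label{eq:contraction}
|g\zeta-go|\leq C_\eta e^{-\mu(g)} .
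\end{equation}
This is a direct computation for translations along a diameter, and the general case follows by composing with rotations.

Fix a basis of $\Gamma$, and let $\Gamma$ act through either $j$ or $\rho$. By the Morse lemma there is $\eta\in(0,1)$ such that, whenever the product $vw$ is reduced,
\[
1-wo\cdot v^{-1}o=\frac{\cosh\mu(vw)}{\cosh\mu(v)\cosh\mu(w)}\geq2\eta .
\]
For a reduced word $w$ of length $n$, let $\mc B_w\subset\C^2\times\C^2$ be the product of the balls of radius $\eta$ centered at $j(w)o$ and $\rho(w)o$. If $vw$ is reduced, then $\kappa_{j(v)}(\zeta_1)$ and $\kappa_{\rho(v)}(\zeta_2)$ have positive real part on $\mc B_w$. By \eqref{eq:contraction} and \eqref{eq:domination}, we can fix $n$ so large that $C_\eta e^{-\mu(v)}<\eta/2$ for $|v|=n$ in both representations, and that
\[
v\,\mc B_w\Subset\mc B_v,\qquad|\kappa_{j(v)}|\geq2|\kappa_{\rho(v)}|\geq2\ \text{ on }\mc B_w
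\]
whenever $|v|=|w|=n$ and $vw$ is reduced. On the direct sum over $|w|=n$ of the spaces of bounded holomorphic functions on $\mc B_w$, define
\[
(\mc Lh)_w(\zeta):=\sum_{|v|=n,\ vw\text{ reduced}}\kappa_{j(v)}(\zeta_1)^{-s_1}\kappa_{\rho(v)}(\zeta_2)^{-s_2}\,h_v(v\zeta).
\]
This operator is entire in $z$, and it is compact by Montel's theorem. Its norm tends to $0$ as $z\to+\infty$. By the analytic Fredholm theorem, $(1-\mc L)^{-1}$ is meromorphic on $\C$, with polar parts of finite rank. It does not depend on $\mc C$.

Let $h(\zeta):=(1-x\cdot\zeta_1)^{-s_1}(1-y\cdot\zeta_2)^{-s_2}$. By \eqref{eq:contraction}, there is $k_0$, depending on $\mc C$, with the following two properties. First, the sum defining $\mc L^{k_0}h$ is bounded and holomorphic on each $\mc B_w$. Second, $v(x',y')\in\mc B_w$ whenever $|v|\geq k_0n$ and $v$ begins with $w$. We cut each reduced word of length at least $2k_0n$ into blocks of length $n$, followed by a final piece $v$ with $k_0n\leq|v|<(k_0+1)n$. By \eqref{eq:Klein}, the sum over these words is
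\[
\sum_v\kappa_{j(v)}(x')^{-s_1}\kappa_{\rho(v)}(y')^{-s_2}\,\big((1-\mc L)^{-1}\mc L^{k_0}h\big)\big(v(x',y')\big),
\]
multiplied by a factor depending on $(x,y)$ and a factor depending on $(x',y')$, both entire in $z$. The three assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
As in \cite{DGM}, we expand the Green function into Poincar\'e series. Choose $\mc C$ so that $\psi$ and $\psi'$ are supported in $\mc C^2$. Omit from $m$ finitely many terms, so that $d_1,d_2\geq1$ in the remaining ones. The omitted terms are meromorphic, with poles only at non-positive integers $s$. By \eqref{eq:expansion} and \eqref{eq:phi}, the rest is the integral of $\psi(x',y')\overline{\psi'(x,y)}$ against
\[
2\cot(\pi z)\sum_{k,l\geq0}q_k(z)\Big(q_l(-z)\,\mc D(s+2k,1-s+2l)-q_l(z)\,\mc D(s+2k,s+2l)\Big).
\]
Both $d_1$ and $d_2$ are comparable to the word length of $\gamma$, up to an additive constant. Hence, on a given compact subset of $\C$, the terms with $k+l\geq N$ converge absolutely and can be summed, apart from the poles of the coefficients, which lie in $\frac12\Z$. Here $N$ does not depend on $\mc C$. Lemma \ref{lem:transfer} applies to the finitely many other terms. With \eqref{eq:mR}, this gives the meromorphic continuation.

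By Stone's formula, the spectrum of $\Box|_{\Hs}$ below $1/4$ is a finite set. It is contained in $(0,1/4)$, because $\delta_\Gamma$ is at most the critical exponent of $j(\Gamma)$, which is less than $1$. At $z_0\in(0,1/2)$ the residue of $m(z;\psi,\psi')$ is $(2z_0)^{-1}\cjg\Pi v_\psi,v_{\psi'}\cjd$, where $\Pi$ is the projection onto the eigenspace of $\frac14-z_0^2$. By Lemma \ref{lem:transfer}, the rank of this form is bounded independently of $\mc C$, so $\Pi$ has finite rank. The last assertion follows from Theorems \ref{thm:1} and \ref{thm:2}.
\end{proof}

\end{document}
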